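\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IC}{\mathbb C}
\newcommand{\ID}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
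\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[The kicked rotor with a fixed period]{On non-perturbative localization
for the quantum kicked rotor with a fixed Diophantine period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Floquet operator
\[
U(K)=e^{2\pi i a n^2}\,e^{-iKV(\theta)}
\]
of the quantum kicked rotor, where $V$ is real-analytic. Let $a$ be any
Diophantine number, for instance the golden mean. We prove that for all kick
strengths $K$ outside a set of Hausdorff dimension zero, $U(K)$ has pure point
spectrum with exponentially decaying eigenfunctions, and the energy stays
bounded in time. The kick need not be small, and no frequencies or
quasi-energies are removed.
\end{abstract}

\maketitle

\section{Statement of the main results}

Consider the unitary operator
\begin{equation}\label{eq:U}
U=U(K)=D\,e^{-iKV},\qquad (D\psi)(n)=e(an^2+bn)\psi(n),\qquad e(x)=e^{2\pi ix},
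\end{equation}
on $\ell^2(\IZ)$, which we identify with $L^2(\TT)$ by means of Fourier series.
Here $V$ is multiplication by a real-analytic function $V:\TT\to\IR$, and
$K\in\IR$. For $V(\theta)=\cos2\pi\theta$ and $b=0$ this is the kicked rotor of
Casati, Chirikov, Izrailev and Ford~\cite{CCIF}, that is, the quantized standard
map. Up to a constant factor, $a$ is the period of the kicks, or equivalently
Planck's constant. A quasi-momentum $\beta$ corresponds to $b=2a\beta$. The phases
$an^2+bn$ are generated by the skew-shift with frequency~$2a$.

Let $\|\cdot\|$ denote the distance to $\IZ$. We assume that for some $c>0$, $A\ge1$
\begin{align}
\|ka\|&\ge c|k|^{-A} &&\text{for all integers } k\ne0,\label{eq:DC1}\\
\|k(la+b)\|&\ge c(|k|+|l|)^{-A} &&\text{for all integers } k\ne0,\ |l|\ge2.\label{eq:DC2}
\end{align}
If $b=0$, or more generally if $b=2a\beta$ with rational $\beta\in(-1,1)$,
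then \eqref{eq:DC2} follows from \eqref{eq:DC1} after a change of constants.
Condition \eqref{eq:DC1} holds for every algebraic irrational. By \cite{Mah} it
also holds for $a=-1/(4\pi)$, which corresponds to $\hbar=1$.

\begin{theorem}\label{th:main}
Assume \eqref{eq:DC1} and \eqref{eq:DC2}. There is a set $\cK\subset\IR$ of
Hausdorff dimension zero such that for each $K\notin\cK$ the following assertions
hold with some $\gamma_0>0$ and $n_0$:
\begin{enumerate}
\item $U(K)$ has an orthonormal basis of eigenfunctions, each of which obeys
$|\psi(n)|\le C_\psi e^{-\gamma_0|n|}$;
\item $\sup_{t\in\IZ}|\la\delta_n,U(K)^t\delta_m\ra|\le e^{-\gamma_0|n|}$
whenever $|n|\ge\max(n_0,8|m|)$;
\item $\sup_{t\in\IZ}\|U(K)^t\psi\|_{H^s(\TT)}\le C(s,K)\|\psi\|_{H^s(\TT)}$ for
all $s\ge0$.
\end{enumerate}
The rate $\gamma_0$ can be chosen uniformly for $K$ in bounded sets.
\end{theorem}

The classical diffusion is suppressed at the exceptional kick strengths as well.

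\begin{theorem}\label{th:log}
Assume \eqref{eq:DC1}. Then for every $b$, every $K$ and all $t\ge2$
\[
\sum_n n^2\,|\la\delta_n,U(K)^t\delta_0\ra|^2\le C(a,V,K)\,(\log t)^{48(2A+1)}.
\]
\end{theorem}

What is new in Theorem~\ref{th:main} is that the period is prescribed while the
kick may be arbitrarily large. Localization was observed numerically
in~\cite{CCIF}, and Fishman, Grempel and Prange~\cite{FGP} related it to the
Anderson model. Some arithmetic condition is necessary: rational periods lead to
ballistic motion~\cite{IS}, and Liouville periods can lead to continuous
spectrum~\cite{CG}. De Bi\`evre and Forni~\cite[\S3.1]{DF} name dynamical
localization at a quadratic irrational period and large coupling as the main
open problem about this model. Theorem~\ref{th:main} solves this problem up to a
zero-dimensional set of couplings.

Bourgain~\cite{Bou}, building on the work of Bourgain, Goldstein and
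Schlag~\cite{BGS} on the skew-shift, proved localization for small kicks and
$(a,b)$ outside a set of small measure. Chan, Goldstein and Schlag~\cite{CGS}
obtained a non-perturbative theorem for skew-shift Schr\"odinger operators. They
assume positive Lyapunov exponents, and they remove null sets of frequencies,
phases and energies. Two nearest neighbor relatives of \eqref{eq:U} have been
treated without a smallness condition, in both cases for almost every frequency.
These are electric quantum walks, by Cedzich and Werner~\cite{CW}, and the
operator $\lambda\Delta+\tan\pi(\theta+n^2\alpha)$, by Shi and Wen~\cite{SW}.
Localization at a fixed frequency is known for the shift, for instance for the
almost Mathieu operator~\cite{Jit} and for large analytic
potentials~\cite{Eli,CSZ}, where the phase serves as a parameter.

Our starting point is the principle, used in \cite{CGS}, that a characteristic
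determinant can be estimated through the distribution of its zeros, with no
induction on transfer matrices. Three further ingredients are needed.

First, we need a substitute for the positivity of the Lyapunov exponent. In
Section~\ref{sec:2} we show that the speed of propagation vanishes for every $K$.
The proof combines the dynamical notion of a reflectionless state, which comes
from Kotani theory~\cite{Kot,BRS}, with Jensen's inequality in the
quasi-momentum, in the manner of Herman~\cite{Her}.

Second, in Section~\ref{sec:3} we turn zero speed into exponential decay by means
of the Cayley--Hamilton theorem. This is a rigorous form of the argument of
Chirikov, Izrailev and Shepelyansky~\cite{CIS} that a wave packet stops spreading
once it resolves the level spacing. The equidistribution of eigenvalues which is
required here is proved by the method of~\cite{SW}.

Third, double resonances must be eliminated, and this is the main difficulty. When
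$a$ or $b$ is varied, the eigenvalues of distant blocks move at different speeds.
No such transversality is available in~$K$. We show instead that a resonance
which persists on a set of $K$ that is not extremely small can be continued all
the way to $K=0$, where it contradicts~\eqref{eq:DC2}. The eigenvalues have branch
points exponentially close to the real axis, so this is a quasi-analytic
continuation, reminiscent of that for functions with fast rational
approximation~\cite{Gon}. We carry it out in Sections~\ref{sec:4} and~\ref{sec:5}
by potential theory on the Riemann surface of the eigenvalues.

Let us also indicate what the theorems leave open.
\begin{itemize}
\item[(1)] We do not know whether $\cK$ can be taken to be empty. The theory of rank
one perturbations~\cite{DMS} suggests that localization fails on a dense $G_\delta$
set of $K$, in which case Theorem~\ref{th:main} would be essentially optimal.
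\item[(2)] The proof gives no effective lower bound for $\gamma_0$. In particular,
it does not address the predicted law $\gamma_0^{-1}\asymp K^2$.
\item[(3)] Section~\ref{sec:2} uses the fact that the phases enter \eqref{eq:U}
through a unitary factor. It does not apply to Schr\"odinger operators with a
small bounded skew-shift potential.
\end{itemize}

\section{Vanishing of the speed of propagation for skew-shift phases}\label{sec:2}

In this section we only use that $a$ is irrational. Fix $K_0\ge1$ for the rest of
the paper. Constants may depend on $V$, $a$ and $K_0$. Unless stated otherwise, $K$
is real and $|K|\le K_0+2$. Let $(X\psi)(n)=n\psi(n)$, and let $P_k$ be the
projection onto the sites $n\ge k$. For an interval $I\subset\IZ$, which is always
finite or equal to $\IZ$, set
\[
U_I=U_I(K)=D\exp(-iK\,\one_IV\one_I).
\]
This operator preserves $\ell^2(I)$ and is diagonal on its complement.

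The entries of $V$ decay exponentially. By Schur's test there is $\eta_0>0$ such
that
\begin{equation}\label{eq:LR}
\|e^{\eta F(X)}U_I^te^{-\eta F(X)}\|\le e^{C|\eta t|}
\end{equation}
for all $1$-Lipschitz $F$ and all complex $\eta$ with $|\eta|\le\eta_0$. If
$I\subsetneq I'$ and $d(n)=\dist(n,I'\setminus I)$, then $d(m)+d(n)\le|m-n|$ at
each nonzero entry of $\one_{I'}V\one_{I'}-\one_IV\one_I$. Hence Duhamel's formula
gives
\begin{equation}\label{eq:local}
\|e^{\eta_0d(X)}(U_{I'}^t-U_I^t)e^{\eta_0d(X)}\|\le C(t).
\end{equation}

Until Corollary~\ref{cor:speed} we keep $K$ fixed and put $W=e^{-iKV}$. We write
$D_y$ and $U_y$ for $D$ and $U$ with $b=y$, and $U_\xi=e(x)U_y$ for
$\xi=(x,y)\in\TT^2$. Then
\begin{equation}\label{eq:cov}
U_\xi(m+1,n+1)=U_{T\xi}(m,n),\qquad T(x,y)=(x+y+a,\;y+2a).
\end{equation}
The skew-shift $T$ is uniquely ergodic~\cite{Fur}.

Let $P_+=P_0$, $P_-=1-P_0$, $\varrho=e^{-\eta_0|X|/2}$, and
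\[
H=P_+WP_-,\quad \tilde H=\varrho^{-1}H\varrho^{-1},\quad
B_+=P_+WP_+D_y,\quad B_-=P_-W^*P_-D_y^*.
\]
The entries of $\tilde H$ are $O(e^{-\eta_0(|m|+|n|)/2})$, so its singulvalues decay exponentially. For $0<r<1$ define
\[
R_\pm=\varrho\bigl(1-re(\pm x)B_\pm\bigr)^{-1}\varrho,\qquad
\Delta_r(x,y)=\det\bigl(1-R_-\tilde H^*R_+\tilde H\bigr).
\]

\begin{lemma}\label{lem:jensen}
With $\log^-=\max(-\log,0)$, one has
$\sup_{r<1}\int_{\TT^2}\log^-|\Delta_r|\,dx\,dy<\infty$.
\end{lemma}

\begin{proof}
If $B$ is a contraction, then $\la f,(1-\zeta B)^{-1}f\ra$ has nonnegative real part
for $|\zeta|<1$. Kolmogorov's inequality and polarization give
\[
\int_\TT|\la f,(1-re(x)B)^{-1}g\ra|^{1/2}dx\le C(\|f\|\|g\|)^{1/2}.
\]
Summing over the entries, we obtain
\begin{equation}\label{eq:kolm}
\int_\TT\|\varrho(1-re(\pm x)B_\pm)^{-1}g\|^{1/2}dx\le C\|g\|^{1/2},\qquad
\int_\TT\|R_\pm\|^{1/2}dx\le C .
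\end{equation}
Since $\log(1+s)\le4s^{1/4}$, the bound for a determinant in terms of singular values
yields $\log|\Delta_r|\le C\|R_-\|^{1/4}\|R_+\|^{1/4}$. Thus
$\int\log^+|\Delta_r|\le C$, and it suffices to bound $\int\log|\Delta_r|$ from
below.

Substitute $(x,y)=(x'+y',2y')$, which preserves Haar measure, and put
$\omega=e(y')$. For $n\ge0$ the $n$th entry of $e(x)D_y$ is
$e(x'+an^2)\omega^{2n+1}$. For $n<0$ the $n$th entry of $e(-x)D_y^*$ is
$e(-x'-an^2)\omega^{|2n+1|}$. Consequently, for fixed $x'$, both $e(x)B_+$ and
$e(-x)B_-$ extend to families of contractions that are analytic for $|\omega|<1$,
strongly continuous for $|\omega|\le1$, and zero at $\omega=0$. Since $\varrho$ is
compact, $\Delta_r$ extends to a function of $\omega$ in the disk algebra. By
Jensen's inequality
\[
\int_{\TT^2}\log|\Delta_r|\ge\log|\det(1-\varrho H^*H\varrho^{-1})|.
\]
If the last determinant vanished, there would be $0\ne g\in\Ran P_-$ with $H^*Hg=g$.
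By unitarity of $W$ this means $P_-WP_-g=0$. Splitting the Fourier series of $V$
into its two halves factors the Toeplitz operator $P_-WP_-$ into two invertible
triangular operators on $\Ran P_-$. So there is no such~$g$.
\end{proof}

Call $\phi\ne0$ \emph{transmitted} for $U_y$ if its spectral measure has a bounded
density and
\[
\liminf_{t\to+\infty}\|P_+U_y^{-t}\phi\|=0,\qquad
\liminf_{t\to+\infty}\|P_-U_y^{t}\phi\|=0 .
\]

\begin{lemma}\label{lem:notrans}
For almost every $y$ there is no transmitted vector.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:jensen} and Fatou's lemma, it is enough to show that the existence
of a transmitted $\phi$ implies $\int\log^-|\Delta_r(x,y)|\,dx\to\infty$ as $r\to1$.
Let $u(t)=P_-U_y^t\phi$ and $v(t)=P_+WU_y^t\phi$. Then
\begin{equation}\label{eq:rec}
v(t)=B_+v(t-1)+Hu(t),\qquad u(t)=B_-u(t+1)+H^*v(t).
\end{equation}
Since the spectral density is bounded, $\sum_t|\la f,U_y^t\phi\ra|^2\le C\|f\|^2$ for
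all $f$. Hence the series $\hat u(x)=\sum_te(tx)\varrho u(t)$ and
$\hat v(x)=\sum_te(tx)\varrho v(t)$ converge in $L^2(\TT;\ell^2)$. Moreover
$\hat u\not\equiv0$, because $\limsup_{t\to\infty}\|u(-t)\|=\|\phi\|$.

The entries of $R_\pm$ belong to the Hardy space $H^{1/2}$ in the variable
$re(\pm x)$, with the summable bounds used in \eqref{eq:kolm}. So $R_\pm$ converge
in measure, in operator norm, to limits $R_\pm(x)$ as $r\to1$. For $\zeta=re(x)$
the first relation in \eqref{eq:rec} gives
\[
\sum_{t\ge-S}\zeta^t\varrho v(t)-R_+\tilde H\sum_{t>-S}\zeta^t\varrho u(t)
=\zeta^{-S}\varrho(1-\zeta B_+)^{-1}v(-S).
\]
Let $r\to1$, and then let $S\to\infty$ along a sequence for which
$\|v(-S)\|=\|P_+U_y^{1-S}\phi\|\to0$. By \eqref{eq:kolm} we obtain
$\hat v=R_+\tilde H\hat u$ almost everywhere. In the same way, multiplying the second
relation by $\zeta^{-t}$ with $\zeta=re(-x)$ and summing over $t<S$, we obtain
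$\hat u=R_-\tilde H^*\hat v$. Therefore $\Delta_r(\cdot,y)\to0$ in measure on the set
$\{\hat u\ne0\}$, which has positive measure.
\end{proof}

The current is $J=U_\xi^*[X,U_\xi]=W^*XW-X$, which is multiplication by
$-KV'/2\pi$. The local currents $j_k=U_\xi^*[P_k,U_\xi]=W^*P_kW-P_k$ satisfy
\begin{equation}\label{eq:jk}
|j_k(m,n)|\le Ce^{-c(|m-k|+|n-k|)},\qquad \sum_kj_k(m,n)=J(m,n).
\end{equation}
For $t\ne0$ define $J_t$ by $U_y^{-t}XU_y^t=X+tJ_t$. For $t>0$ one has
\[
J_t=\frac1t\sum_{s=0}^{t-1}U_y^{-s}JU_y^s,\qquad
J_{-t}=\frac1t\sum_{s=1}^{t}U_y^{s}JU_y^{-s}.
\]

\begin{prop}\label{prop:mean}
$\int_\TT\|XU_y^t\delta_0\|^2dy=o(t^2)$ as $t\to\infty$.
\end{prop}

\begin{proof}
Consider the bounded measurable families $Y_\xi$ that are covariant in the sense
of \eqref{eq:cov}. On this algebra $\tau(Y)=\int Y_\xi(0,0)\,d\xi$ is a trace, so
$Y\mapsto U^*YU$ is an invertible isometry for the norm $\tau(Y^*Y)^{1/2}$. By von
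Neumann's ergodic theorem, $J_t$ has the same limit in this norm as $t\to+\infty$
and as $t\to-\infty$. We have $\tau(Y^*Y)=\int\|Y_\xi\delta_n\|^2d\xi$ for each $n$,
and $\|J_t\|\le\|J\|$. Hence there is a sequence $t_i\to\infty$ such that, for almost
every $y$, both $J_{t_i}$ and $J_{-t_i}$ converge strongly to a bounded self-adjoint
operator $\bar J_y$. This family is covariant and commutes with $U_y$. We must show
that $\bar J=0$.

Suppose not. Since $\tau(\bar J)=\tau(J)=0$, there is $\ve>0$ such that the projection
$\Pi=\one_{[\ve,\infty)}(\bar J)$ has $\tau(\Pi)>0$. By \eqref{eq:jk} and
covariance,
\[
\int\tr(j_0\Pi_y)\,dy=\tau(J\Pi)=\tau(J_t\Pi)=\tau(\bar J\Pi)>0.
\]
Fix $y$ such that the strong limits exist and $\tr(j_0\Pi_y)\ne0$. Let $E$ be the
spectral resolution of $U_y$ and $\mu_n=\la\delta_n,E\delta_n\ra$. The measure
$\nu=\tr(j_k\Pi_yE(\cdot))$ does not depend on $k$, because
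$j_k-j_{k+1}=U_y^*\one_{\{k\}}U_y-\one_{\{k\}}$. By \eqref{eq:jk},
\[
|\nu|\le C\sum_ne^{-c|n|}\,\frac1L\sum_{k=1}^L\mu_{n+k}\qquad\text{for all }L\ge1.
\]
The averages $L^{-1}\sum_k\mu_{n+k}$ converge weakly to Lebesgue measure. Indeed,
by unique ergodicity their Fourier coefficients of order $t\ne0$ tend to
$\int e(tx)U_{y'}^t(0,0)\,dx\,dy'=0$. Thus $\nu$ is absolutely continuous and
nonzero. It follows that $\Ran\Pi_y$ contains a vector $\phi\ne0$ with bounded
spectral density.

Along $t=\pm t_i$ the operators $t^{-1}U_y^{-t}XU_y^t$ converge to $\bar J_y$ on
finitely supported vectors, hence in the strong resolvent sense. Let $f$ be bounded
and continuous, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\ve,\infty)$. Then
$\|f(X/t)U_y^t\phi\|\to\|f(\bar J_y)\phi\|=0$ along $t=\pm t_i$, so $\phi$ is
transmitted. This holds for a set of $y$ of positive measure, in contradiction with
Lemma~\ref{lem:notrans}.
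\end{proof}

We now pass from convergence in the mean to convergence in operator norm.

\begin{prop}\label{prop:norm}
$\sup_y\|[X,U_y^t]\|=o(t)$ as $t\to\infty$.
\end{prop}

\begin{proof}
For large $M$ let $F_\xi=M^{-1}\sum_{s=1}^MU_\xi^s$ and
\[
q(\xi)=\sum_{m,n}e^{(|m|+|n|)/M}\,\bigl|[P_0,F_\xi](m,n)\bigr|^2 .
\]
The function $q$ is continuous. Parseval's identity in $x$, together with
\eqref{eq:cov}, the Cauchy--Schwarz inequality and \eqref{eq:LR}, gives
\[
\int q=\frac1{M^2}\sum_{s=1}^M\int\sum_n|n|e^{|n|/M}|U_y^s(n,0)|^2dy
\le\frac C{M^2}\sum_{s=1}^M\Bigl(\int\|XU_y^s\delta_0\|^2dy\Bigr)^{1/2}.
\]
Given $\delta>0$, Proposition~\ref{prop:mean} allows us to fix $M$ with
$\int q<\delta^2/4$. Call $k$ \emph{good} if $q(T^k\xi)\le\delta^2$. By unique
ergodicity there is $L$ such that, for every $\xi$, at least half of the points of
any interval of length $L$ are good.

Let $\phi\in\ell^2$, $c_k=\la\phi,j_k\phi\ra$ and
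$\ve=\|\phi\|\,\|(U_\xi-1)\phi\|$. Since
$c_k-c_{k+1}=|U_\xi\phi(k)|^2-|\phi(k)|^2$, the total variation of $(c_k)$ is at most
$2\ve$. Hence
\[
\sum_k|c_k|\le2\sum_{k\text{ good}}|c_k|+2L\ve .
\]
Next, $[P_k,U_\xi^s]=\sum_{r=0}^{s-1}U_\xi^{s-r}j_kU_\xi^r$, and
$\sum_k|\la f,j_kg\ra|\le C\|f\|\|g\|$ by \eqref{eq:jk}. Therefore
\[
\sum_k\Bigl|\la\phi,[P_k,F_\xi]\phi\ra-\frac{M+1}2c_k\Bigr|\le CM^2\ve .
\]
For good $k$ the Cauchy--Schwarz inequality gives
\[
|\la\phi,[P_k,F_\xi]\phi\ra|\le\delta\sum_ne^{-|n-k|/M}|\phi(n)|^2,
\]
and the sum of these bounds over $k$ is at most $3M\delta\|\phi\|^2$. Altogether,
\begin{equation}\label{eq:virial}
|\la\phi,J\phi\ra|\le12\delta\|\phi\|^2+C_\delta\|\phi\|\,\|(U_\xi-1)\phi\|
\qquad\text{for all }\xi,\phi.
\end{equation}
For a unit vector $\psi$ put $\phi_x=t^{-1/2}\sum_{s=0}^{t-1}e(sx)U_y^s\psi$. Then
$\int\|\phi_x\|^2dx=1$, $\int\la\phi_x,J\phi_x\ra dx=\la\psi,J_t\psi\ra$, and
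$\|(U_\xi-1)\phi_x\|\le2t^{-1/2}$. Integrating \eqref{eq:virial} in $x$, we find
$t^{-1}\|[X,U_y^t]\|=\|J_t\|\le12\delta+2C_\delta t^{-1/2}$.
\end{proof}

\begin{corollary}\label{cor:speed}
There are $\eta\in(0,\eta_0]$ and $C$ such that for all $b$, all $|K|\le K_0+2$, all
intervals $I$ and all $t\ge0$
\[
\|e^{\pm\eta X}U_I^te^{\mp\eta X}\|\le Ce^{\eta t/20}.
\]
\end{corollary}

\begin{proof}
The norm $\|[X,U^t]\|$ is subadditive in $t$, and it is continuous in $K$ uniformly
in $b$. By Proposition~\ref{prop:norm} and compactness there is $M$ with
$\|[X,U^M]\|\le M/100$ for all $b$ and all $|K|\le K_0+2$.

Let $I$ be finite and $R$ large. Choose $F$ with $0\le F'\le1$ and $|F''|\le C/R$,
such that $F'=0$ outside $I$ and within distance $R$ of its endpoints, while $F'=1$
on the part of $I$ at distance more than $2R$ from the endpoints. Then $n-F(n)$
oscillates by at most $4R$ on $I$, so $\|[X-F(X),U_I^t]\|\le8R$ for all $t$. By
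Taylor's formula, \eqref{eq:LR}, \eqref{eq:local} and Schur's test,
\[
\bigl\|[F(X),U_I^M]-F'(X)[X,U^M]\bigr\|\le C(M)/R .
\]
Hence $\|[X,U_I^{nM}]\|\le8R+n(M/100+C(M)/R)$. Choosing first $R$ and then $n$, we
find $M'=nM$ with $\|[X,U_I^{M'}]\|\le M'/40$ for all $I$. By \eqref{eq:LR} and
Cauchy's estimates,
\[
\|e^{\pm\eta X}U_I^{M'}e^{\mp\eta X}\|\le1+\eta M'/40+C(M')\eta^2\le e^{\eta M'/20}
\]
for small $\eta$. The corollary follows by iteration.
\end{proof}

\section{Estimates on characteristic determinants and the proof of
Theorem~\ref{th:log}}\label{sec:3}

From now on we assume \eqref{eq:DC1} and set $\kappa=1/(24(2A+1))$. For a finite
interval $I$ let $\sigma_I=\sigma_I(K)$ be the spectrum of $U_I(K)$ on $\ell^2(I)$,
and let $\chi_I(z)=\chi_I(K,z)$ be the corresponding monic characteristic
polynomial. All estimates in this section are uniform in $b$ and in the position
of $I$, and they hold once $|I|$ is large enough.

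\begin{lemma}\label{lem:det}
For real $K$ with $|K|\le K_0+2$,
\begin{align}
\log|\chi_I(z)|&\le|I|^{1-2\kappa}&&\text{if }|z|=1,\label{eq:up}\\
\log|\chi_I(z)|&\ge-|I|^{1-2\kappa}&&\text{if }1\le|z|\le2,\
\dist(z,\sigma_I)\ge e^{-3|I|^\kappa}.\label{eq:low}
\end{align}
For complex $K$ with $|\Re K|\le K_0+1$ and $|\Im K|\le r\le1$, and for
$|z|\le e^{r\|V\|}$,
\begin{equation}\label{eq:cplx}
|I|^{-1}\log|\chi_I(K,z)|\le C_0(r+|I|^{-2\kappa}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\ve=e^{-3|I|^\kappa}$ and $f(\theta)=\log\max(|z-e(\theta)|,\ve)$. The variation
of $f$ is at most $C|I|^\kappa$. Also $\int f\ge0$, and $\int f\le C\ve$ if $|z|=1$.
By Lemma~\ref{lem:disc} of Appendix~A and Koksma's inequality~\cite{KN}, the sum of
$f$ over the eigenphases differs from $|I|\int f$ by at most $C|I|^{1-3\kappa}$. This
proves \eqref{eq:up} and \eqref{eq:low}.

For $|z|=1$ the function $|I|^{-1}\log|\chi_I(\cdot,z)|$ is subharmonic, and it is at
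most $C$ on the rectangle $|\Re K|\le K_0+2$, $|\Im K|\le1$. By \eqref{eq:up} and the
two-constants theorem in each half of the rectangle, it is at most
$|I|^{-2\kappa}+C|\Im K|$ for $|\Re K|\le K_0+1$. Since $\chi_I$ has degree $|I|$ in
$z$, \eqref{eq:cplx} follows.
\end{proof}

\begin{prop}\label{prop:CH}
There is $\gamma>0$ with the following property. Let $I\subset I'$ be intervals, with
$I'=\IZ$ allowed, and let $m\in I$ obey $\dist(m,I'\setminus I)\ge|I|/10$. Then for
every polynomial $f$ of degree at most $|I|$
\begin{equation}\label{eq:poly}
\|(f(U_{I'})-f(U_I))\delta_m\|\le e^{-2\gamma|I|}\max_{|z|=1}|f(z)| .
\end{equation}
In particular,
\begin{equation}\label{eq:CH}
\|\chi_I(U_{I'})\delta_m\|\le e^{-\gamma|I|},
\end{equation}
and every normalized eigenvector $\psi$ of $U_{I'}$ with eigenvalue $z$ obeys
\begin{equation}\label{eq:eig}
|\chi_I(z)|\,|\psi(m)|\le e^{-\gamma|I|}.
\end{equation}
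\end{prop}

\begin{proof}
For \eqref{eq:poly} we may assume $I\ne I'$. Let $d=\dist(\cdot,I'\setminus I)$ and
$0\le t\le|I|$. By \eqref{eq:local} and Corollary~\ref{cor:speed},
\begin{align*}
\|(U_{I'}^t-U_I^t)\delta_m\|&\le C\sum_{s<t}\|e^{-\eta d(X)}U_I^s\delta_m\|\\
&\le Ce^{-\eta d(m)}\sum_{s<t}\|e^{\eta|X-m|}U_I^s\delta_m\|\le C|I|e^{-\eta|I|/20}.
\end{align*}
The coefficients of $f$ are bounded by $\max_{|z|=1}|f|$, so \eqref{eq:poly} holds
with $\gamma=\eta/50$. By the Cayley--Hamilton theorem $\chi_I(U_I)\delta_m=0$. Thus
\eqref{eq:CH} follows from \eqref{eq:poly} and \eqref{eq:up}. Pairing with $\psi$
gives \eqref{eq:eig}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:log}]
Take $K_0\ge|K|$, $I=[-N,N]$ with $N$ large, and $2\le t\le e^{N^\kappa}$. Write
$z^t=g\chi_I+f$ with polynomials $g,f$ and $\deg f<|I|$. For $|z|=1$
\[
g(z)=\frac1{2\pi i}\oint_{|\zeta|=1+1/t}\frac{\zeta^t}{\chi_I(\zeta)}
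\frac{d\zeta}{\zeta-z}.
\]
By \eqref{eq:up} and \eqref{eq:low}, $g$ and $f$ are at most $e^{o(N)}$ on the unit
circle. By Proposition~\ref{prop:CH}, $U^t\delta_0$ is within $e^{-\gamma N}$ of
$f(U_I)\delta_0$, which is supported in $I$. This holds for all
$N\ge\max(C,(\log t)^{1/\kappa})$, and the theorem follows.
\end{proof}

\begin{defi}
An \emph{$\ell$-block} is an interval $Q$ with $\ell\le|Q|\le10\ell$. It is
\emph{$z$-resonant} at $K$ if $\dist(z,\sigma_Q(K))<e^{-\ell^\kappa}$. For any two
finite intervals we set
\[
\cR_\ell(Q,Q')=\bigl\{K\in[0,K_0]:\dist(\sigma_Q(K),\sigma_{Q'}(K))
<3e^{-\ell^\kappa}\bigr\}.
\]
\end{defi}

\begin{lemma}\label{lem:sub}
Let $\ell$ be large and $\ell\le|I|\le e^{\sqrt\ell}$. Let $z\in\sigma_I$, and let $m$
be a point at which a corresponding eigenvector in $\ell^2(I)$ has maximal modulus.
Then the $\ell$-block $Q=I\cap[m-\ell,m+\ell]$ obeys
$\dist(z,\sigma_Q)<\frac12e^{-\ell^\kappa}$. Consequently, if $t\ge2\ell$ and
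$I_1,I_2$ are $t$-blocks of length at most $e^{\sqrt\ell}$, then
\begin{equation}\label{eq:sub}
\cR_t(I_1,I_2)\subset\bigcup\bigl\{\cR_\ell(Q_1,Q_2):Q_i\subset I_i
\text{ an $\ell$-block}\bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:eig}, $|\chi_Q(z)|\le|I|^{1/2}e^{-\gamma\ell}<\exp(-|Q|^{1-2\kappa})$. Now
use \eqref{eq:low}. The inclusion follows from the triangle inequality.
\end{proof}

\section{Superharmonic functions on branched covers in a general
setting}\label{sec:4}

Let $\ID$ be the unit disk and let $\pi:\Sigma\to\ID$ be a finite branched cover, not
necessarily connected. A positive superharmonic function on $\Sigma$ that is large
on one sheet may spread its mass over very many sheets as the base point moves. The
following proposition shows that a second superharmonic function can serve as a
barrier against this spreading, with constants independent of the cover.

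For $S\subset[-\frac12,\frac12]$ of positive measure and a function $f$ on $\Sigma$
put
\[
\la f\ra_S=\frac1{\mes S}\int_S\sum_{\pi(\zeta)=x}f(\zeta)\,dx,\qquad
L(S)=\log\frac2{\mes S}.
\]

\begin{prop}\label{prop:step}
There is an absolute constant $c_0\in(0,1)$ such that for all bounded continuous
superharmonic functions $u,w\ge0$ on $\Sigma$, and all $S,S'$ as above,
\[
\bigl\la u\,\one_{\{w<1\}}\bigr\ra_{S'}\ge\frac{c_0}{L(S)}
\bigl\la u\,\one_{\{w\le c_0/L(S')\}}\bigr\ra_S .
\]
\end{prop}

\begin{proof}
Let $g(x,y)=\log|(1-x\bar y)/(x-y)|$ be the Green function of $\ID$, and write $g\nu$
for the potential of a measure $\nu$. We have $g(x,y)\le\log(2/|x-y|)$, and the two
sides are comparable on $[-\frac12,\frac12]^2$. In particular
\[
g(x,y)g(y,z)\le Cg(x,z)\bigl(g(x,y)+g(y,z)\bigr)\qquad
\text{for }x,y,z\in[-\tfrac12,\tfrac12].
\]
Let
\[
\nu_1=\frac{\ve\,\one_S\,dx}{L(S)\mes S},\qquad
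\nu_2=\frac{\ve\,\one_{S'}\,dx}{L(S')\mes S'},\qquad\nu=\nu_1+\nu_2 .
\]
Then $g\nu$ is continuous, vanishes on $\partial\ID$, and is at most $C\ve$. So we can
fix absolute constants $\ve$ and $c_0$ such that $g\nu\le\frac12$ on $\ID$ and
\begin{equation}\label{eq:3G}
g\bigl((g\nu_2)\nu\bigr)\le\tfrac12\,g\nu_2,\qquad g\nu_2\ge4c_0/L(S')\qquad
\text{on }[-\tfrac12,\tfrac12].
\end{equation}
Write $\nu_i=\varphi_i\nu$ with $0\le\varphi_i\le1$. We regard $\varphi_i$ as
functions on $\Sigma$, and we let $\tilde\nu$ be the measure obtained by lifting
$\nu$ to every sheet.

The Green function $G$ of $\Sigma$ is symmetric, and
$\sum_{\pi(\zeta')=x}G(\zeta,\zeta')=g(\pi\zeta,x)$ when $x$ is not a branch value.
Thus $\cG f=\int G(\cdot,\zeta')f(\zeta')\,d\tilde\nu(\zeta')$ has norm at most
$\frac12$ on bounded Borel functions, and $\cG f$ vanishes at the boundary. It is
continuous, since for $0\le f\le1$ both $\cG f$ and $\cG(1-f)$ are lower
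semicontinuous and their sum is continuous. The operator
$\cP=\cG(1+\cG)^{-1}$ is symmetric with respect to $\tilde\nu$. We claim that
\begin{equation}\label{eq:max}
f\le h,\quad h\ge0\text{ continuous and superharmonic}\quad\Longrightarrow\quad
\cP f\le h .
\end{equation}
Indeed, $\cP f=\cG(f-\cP f)$, and $f-\cP f<0$ on the open set $\{\cP f>h\}$. So
$\cP f-h$ is subharmonic on this set, which is then empty by the maximum principle.

Taking $h=0$ shows that $\cP$ preserves positivity. Hence
$\cP\varphi_2\le\cG\varphi_2$, and
$\cP\varphi_2=\cG\varphi_2-\cG\cP\varphi_2\ge\cG\varphi_2-\cG^2\varphi_2$. By
\eqref{eq:3G}, $\cP\varphi_2\ge2c_0/L(S')$ above $[-\frac12,\frac12]$. Let
$\Omega=\{w\le c_0/L(S')\}$ and $\Omega'=\{w<1\}$. By \eqref{eq:max} with $h=w$,
\[
\cP(\one_{\Omega'}\varphi_2)\ge\cP\varphi_2-w\ge c_0/L(S')\qquad
\text{on }\Omega\cap\pi^{-1}(S).
\]
By \eqref{eq:max} with $h=u$ and by symmetry,
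\[
\int u\one_{\Omega'}\varphi_2\,d\tilde\nu
\ge\int\cP(u\one_\Omega\varphi_1)\,\one_{\Omega'}\varphi_2\,d\tilde\nu
\ge\frac{c_0}{L(S')}\int u\one_\Omega\varphi_1\,d\tilde\nu .
\]
This is the assertion.
\end{proof}

We shall apply this, after rescaling, to a small disk in the $K$-plane with real
center. Given intervals $I_1,I_2$, the triples $(K,z_1,z_2)$ with
$z_i\in\sigma_{I_i}(K)$, repeated according to algebraic multiplicity, form a covering
of the disk with finitely many points removed. It extends to a branched cover
$\Sigma$ on which $z_1$ and $z_2$ are holomorphic, and
$|z_i|\le e^{\|V\||\Im K|}$. In this case $\la f\ra_S$ is the average over $K\in S$
of the sum of $f$ over all pairs of eigenvalues.

\section{Elimination of resonances by continuation in the kick
strength}\label{sec:5}

The next proposition transports the absence of resonances from $K=0$ to the whole
of $[0,K_0]$. It assumes that the two blocks have no internal resonances, except
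near a sparse set $\cA$. Given a finite set $\cA\subset\IZ$ and an integer $B\ge2$, we
define the \emph{height} $h(I)$ of an interval as the least integer $h\ge0$ with
$\#(\cA\cap I)<B^h$. Thus $h(I)=0$ exactly when $I\cap\cA=\emptyset$.

\begin{prop}\label{prop:cont}
There is an integer $p=p(\kappa)\ge10$, and for every $B\ge2$ there are $s=s(B)>0$ with
$K_0/s\in\mathbb N$ and $t_*=t_*(B)$, such that the following holds. Let $t_0\ge t_*$ be
an integer, $t_k=t_0^{p^k}$ for $0\le k\le\bar k$, and
$e^{-t_0}\le\mu\le t_{\bar k}^{-20}$. Let $\Lambda_1,\Lambda_2$ be $t_{\bar k}$-blocks
such that
\begin{itemize}
\item[(a)] $\dist(\sigma_{\Lambda_1}(0),\sigma_{\Lambda_2}(0))\ge e^{-t_0^\kappa/2}$;
\item[(b)] if $1\le k\le\bar k$, if $I$ is a $t_k$-block in $\Lambda_1$ or $\Lambda_2$
with $I\cap\cA=\emptyset$, and if $Q,Q'\subset I$ are disjoint $t_{k-1}$-blocks, then
$\mes\cR_{t_{k-1}}(Q,Q')\le\mu$;
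\item[(c)] $\bar k\ge K_0/s+h(\Lambda_1)+h(\Lambda_2)$.
\end{itemize}
Then $\mes\cR_{t_{\bar k}}(\Lambda_1,\Lambda_2)\le t_{\bar k}^{10}\mu$.
\end{prop}

\begin{proof}
For $t_k$-blocks $I_i\subset\Lambda_i$ let
$R_k(I_1,I_2)=\min\{K_0,\,s(k-h(I_1)-h(I_2))\}$. We prove by induction on $k$ that
\begin{equation}\label{eq:ind}
\mes\bigl(\cR_{t_k}(I_1,I_2)\cap[0,R_k(I_1,I_2)]\bigr)\le t_k^{10}\mu .
\end{equation}
By (c), the case $k=\bar k$ is the proposition. There is nothing to prove if
$R_k\le0$, and in particular if $k=0$. So let $R=R_k(I_1,I_2)\ge s$, and write
$t=t_k$, $\ell=t_{k-1}$. Thus $t=\ell^p$, and we take $p>1/\kappa$.

\medskip\noindent\emph{Step 1. Consequences of the inductive hypothesis.}
Let $\cE$ be the union of the following sets:
\begin{itemize}
\item $\cR_\ell(Q_1,Q_2)\cap[0,R_{k-1}(Q_1,Q_2)]$, for all $\ell$-blocks
$Q_i\subset I_i$;
\item $\cR_\ell(Q,Q')$, for each $i$ with $h(I_i)=0$ and all disjoint $\ell$-blocks
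$Q,Q'\subset I_i$.
\end{itemize}
By induction and (b), $\mes\cE\le3(100t\ell)^2\ell^{10}\mu\le t^5\mu\le t^{-15}$. On
triples $(K,z_1,z_2)$ with $z_i\in\sigma_{I_i}(K)$ define
\[
u=\min\Bigl(\log\frac3{|z_1-z_2|},\,t^\kappa\Bigr).
\]
Over small disks with real center, $u$ is nonnegative, continuous and superharmonic.
Call a triple \emph{active} if $K\in[0,R]\setminus\cE$ and $u>\ell$. An active triple
has the following properties.
\begin{itemize}
\item[(i)] $K>R-s$ and $K>e^{-\ell^\kappa}$.
\item[(ii)] Every $z_i$-resonant $\ell$-block $Q\subset I_i$ has $h(Q)=h(I_i)$.
\item[(iii)] If $h(I_i)=0$, then any two $z_i$-resonant $\ell$-blocks in $I_i$
intersect.
\end{itemize}
To see this, let $Q_i\subset I_i$ be any $z_i$-resonant $\ell$-blocks. Such blocks exist
by Lemma~\ref{lem:sub}. Since $|z_1-z_2|<e^{-\ell^\kappa}$, we have
$K\in\cR_\ell(Q_1,Q_2)$, and therefore $K>R_{k-1}(Q_1,Q_2)$. The latter number is at
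least $R-s$, and it is at least $R$ if $h(Q_i)<h(I_i)$ for some $i$. This proves (ii)
and the first part of (i). If $0\le K\le e^{-\ell^\kappa}$, then (a) gives
$|z_1-z_2|\ge e^{-t_0^\kappa/2}-2\|V\|K\ge e^{-\ell^\kappa}$, which proves the second
part of (i). Property (iii) follows from the definition of $\cE$.

Since $e^{-\ell}\le\mu$, the estimate \eqref{eq:ind} will follow once we rule out
\begin{equation}\label{eq:contra}
\mes\bigl(\cR_t(I_1,I_2)\cap[0,R]\setminus\cE\bigr)>e^{-\ell}.
\end{equation}
Assume \eqref{eq:contra}. Above each point of this set there is an active triple with
$u=t^\kappa$.

\medskip\noindent\emph{Step 2. The cores.}
If $h(I_i)>0$, then fewer than $B$ pairwise disjoint $\ell$-blocks in $I_i$ can have
height $h(I_i)$. Hence all $\ell$-blocks in $I_i$ of this height lie in a set
$\cC_i\subset I_i$ which is a union of at most $B$ intervals of length at most
$30\ell$. By (ii), $\cC_i$ contains the $z_i$-resonant $\ell$-blocks of every active
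triple. If $h(I_i)=0$, then by (iii) the $z_i$-resonant $\ell$-blocks of a given active
triple lie in a single interval $\cC_i\subset I_i$ of length at most $30\ell$. This
interval may depend on the triple, but there are at most $t^2$ choices for it.

Divide $[0,R]$ into intervals of length $\rho=s/\lceil\log\ell\rceil$. By the
pigeonhole principle we can fix nonempty sets $\cC_1,\cC_2$ as above, an interval
$S_1\subset[R-s,R]$ of the partition, and $S_0\subset S_1$ with
$\mes S_0\ge e^{-2\ell}$, such that above each $K\in S_0$ there is an active triple with
$u=t^\kappa$ whose resonant blocks lie in $\cC_1$ and $\cC_2$. Put
\[
\cC_i^j=\{m\in I_i:\dist(m,\cC_i)\le15j\ell\}.
\]
Call a triple \emph{$j$-confined} if it is active and, for $i=1,2$, all $z_i$-resonant
$\ell$-blocks in $I_i$ lie in $\cC_i^j$.

\medskip\noindent\emph{Step 3. A chain of disks.}
Let $S_2,S_3,\dots$ be the successive intervals of the partition to the left of $S_1$.
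If $R\ge2s$, we stop at $S_n=[R-s-\rho,R-s]$. If $R=s$, we continue to $[0,\rho]$. We
then pass to $[0,\rho/2]$, $[0,\rho/4],\dots$ until the length is at most
$\ell^{-2\kappa}$, and we end with $S_n=[0,e^{-\ell^\kappa}]$. In both cases
$n\le2\log\ell$, and by (i) there is no active triple above $S_n$.

For $1\le j<n$ let $\ID_j$ be the disk of radius $r_j=2\mes S_j$ centered at the left
endpoint of $S_j$. Let $\ID_0=\ID_1$ and $r_0=r_1$. When $\ID_j$ is rescaled to the
unit disk, $S_j$ and $S_{j+1}$ become subsets of $[-\frac12,\frac12]$. In these
coordinates $L(S_0)\le2\ell$, and $L(S_j)\le2$ for $j\ge1$. Also
$L(S_{j+1})\le\log8$, except at the last step of the case $R=s$. At that step
$L(S_{j+1})\le\ell^\kappa$ and $r_j\le2\ell^{-2\kappa}$.

\medskip\noindent\emph{Step 4. The barriers.}
Fix $j<n$. Let $m\in I_i$ with $\dist(m,\cC_i^j)\ge4\ell$. Choose
$d\in\{\ell,2\ell,4\ell,\dots\}$ with $4d\le\dist(m,\cC_i^j)<8d$, choose $q\in\IZ$
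with $m\in[qd,(q+1)d)$, and set
\[
J(m)=I_i\cap[(q-1)d,(q+2)d).
\]
Then $J(m)\cap\cC_i^j=\emptyset$, $|J(m)|\ge\ell$, and
$\dist(m,I_i\setminus J(m))\ge|J(m)|/10$. Each value of $d$ gives at most $10B$
different intervals. So the family $\cW_i$ of all $J(m)$ has at most $20B\log t$
members. On the cover of $\ID_j$ define
\[
w_j=\min\Bigl\{1,\ \frac2\gamma\sum_{i=1,2}\ \sum_{J\in\cW_i}
\Bigl(C_0(r_j+\ell^{-2\kappa})-\frac{\log|\chi_J(K,z_i)|}{|J|}\Bigr)\Bigr\}.
\]
By \eqref{eq:cplx} every term of the sum is nonnegative. Thus $w_j$ is nonnegative,
continuous and superharmonic. We need three facts about it.

\smallskip
(A) \emph{At a $j$-confined triple, $w_j\le c_0/L(S_{j+1})$.} No $J\in\cW_i$ contains
a $z_i$-resonant $\ell$-block. Lemma~\ref{lem:sub}, applied to $J$, therefore gives
$\dist(z_i,\sigma_J)\ge\frac12e^{-\ell^\kappa}$. By \eqref{eq:low},
\[
w_j\le CBp\,(r_j+\ell^{-2\kappa})\log\ell .
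\]
Since $r_j\log\ell\le2s$, this is at most $c_0/\log8$ if $s$ is small and $\ell$ is
large, in terms of $B$ and $p$. This is our choice of $s$. At the last step of the case
$R=s$ the bound is $O(\ell^{-2\kappa}\log\ell)$, which is at most $c_0\ell^{-\kappa}$.

\smallskip
(B) \emph{Above a real $K$ there are at most $\ell^3$ triples with $w_j<1$.} At such a
triple $|\chi_J(z_i)|\ge e^{-\gamma|J|/2}$ for all $J\in\cW_i$. By \eqref{eq:eig}, every
normalized eigenvector $\psi\in\ell^2(I_i)$ belonging to $z_i$ obeys
\begin{equation}\label{eq:core}
|\psi(m)|\le e^{-\gamma\ell/2}\qquad\text{if }\dist(m,\cC_i^j)\ge4\ell .
\end{equation}
So $\psi$ has at least half of its mass on a fixed set of at most $CB\ell\log\ell$
sites. An orthonormal family of such vectors has at most $2CB\ell\log\ell$ members.

\smallskip
(C) \emph{An active triple with $w_j<1$ is $(j+1)$-confined.} If $h(I_i)>0$, the
required inclusion was noted in Step~2. Let $h(I_i)=0$. By \eqref{eq:core}, the
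maximum point $m$ of an eigenvector is within $4\ell$ of $\cC_i^j$. By
Lemma~\ref{lem:sub} and (iii), every $z_i$-resonant $\ell$-block meets
$[m-\ell,m+\ell]$, and so it lies in $\cC_i^{j+1}$.

\medskip\noindent\emph{Step 5. Iteration.}
Let $M_j=\la u\,\one_{\{j\text{-confined}\}}\ra_{S_j}$. Then $M_0\ge t^\kappa$ and
$M_n=0$. By (B), the triples that are not active contribute at most
\[
\ell^3\bigl(\ell+t^\kappa\mes\cE/\mes S_{j+1}\bigr)\le2\ell^4
\]
to $\la u\one_{\{w_j<1\}}\ra_{S_{j+1}}$. (For $S_n=[0,e^{-\ell^\kappa}]$ the term
containing $\cE$ is absent, because by (a) we have $u\le\ell$ everywhere above this
interval.) Hence Proposition~\ref{prop:step}, together with (A) and (C), gives
\[
M_1+2\ell^4\ge\frac{c_0}{2\ell}M_0,\qquad
M_{j+1}+2\ell^4\ge\frac{c_0}2M_j\quad(1\le j<n).
\]
Since $M_n=0$ and $n\le2\log\ell$, it follows that
$\ell^{p\kappa}=t^\kappa\le M_0\le\ell^{C_1}$ with an absolute constant $C_1$. We choose
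$p>C_1/\kappa$, independently of $B$, and arrive at a contradiction.
\end{proof}

We apply Proposition~\ref{prop:cont} twice. The first application takes place on
scales of size $(\log N)^C$, where hypothesis (b) can fail at only a few places along
the orbit of the skew-shift. The second application crosses these places.

\begin{prop}\label{prop:sep}
Assume \eqref{eq:DC1} and \eqref{eq:DC2}. Let $\Lambda^0=[-2N,2N]$ and
$\Lambda^\pm=\pm[3N,9N]$. Then for all large $N$
\[
\mes\cR_N(\Lambda^0,\Lambda^\pm)\le e^{-(\log N)^2}.
\]
\end{prop}

\begin{proof}
Let
\[
t_0=\lceil(\log N)^{3/\kappa}\rceil,\quad t_k=t_0^{p^k},\quad k_1=K_0/s(2),\quad
M=10t_{k_1},\quad\mu_1=e^{-t_0^\kappa/2}.
\]
At $K=0$ the eigenvalues are the numbers $e(an^2+bn)$. If $|m|,|n|\le10N$, $m\ne n$ and
$|m+n|\ge2$, then \eqref{eq:DC2} gives
\begin{equation}\label{eq:zero}
|e(am^2+bm)-e(an^2+bn)|\ge c'N^{-A}\ge\mu_1 .
\end{equation}

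Call a pair of disjoint intervals $Q,Q'\subset[-10N,10N]$ \emph{bad} if $Q\cup Q'$ has
diameter at most $M$ and $\mes\cR_{t_0}(Q,Q')>\mu_1$. By Lemma~\ref{lem:count} of
Appendix~B with $\lambda=\mu_1$, there are at most $M^C$ bad pairs. Let $\cA$ consist
of the origin and all points of all bad pairs. Then $\#\cA\le(\log N)^{A_1}$, with an
integer $A_1$ independent of $N$.

Let $\Lambda_1,\Lambda_2$ be disjoint $t_{k_1}$-blocks which lie in a common
subinterval of $[-10N,10N]$ that does not meet $\cA$. They lie on the same side of the
origin and contain no bad pair. Apply Proposition~\ref{prop:cont} with $B=2$,
$\bar k=k_1$, $\mu=\mu_1$, and with the empty set in the role of $\cA$. Hypothesis (a)
follows from \eqref{eq:zero}, and (b) holds because $\cR_{t_k}\subset\cR_{t_0}$. We
obtain
\begin{equation}\label{eq:first}
\mes\cR_{t_{k_1}}(\Lambda_1,\Lambda_2)\le t_{k_1}^{10}\mu_1 .
\end{equation}

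Now take $B=p^{4A_1}$ and
\[
k_2=k_1+K_0/s(B)+2+\bigl\lceil2A_1\log\log N/\log B\bigr\rceil .
\]
Then $\log t_{k_2}\le C(\log N)^{1/2}\log\log N$, so that $10t_{k_2}\le N$. Let
$\Lambda_1\subset\Lambda^0$ and $\Lambda_2\subset\Lambda^\pm$ be $t_{k_2}$-blocks. Apply
Proposition~\ref{prop:cont} with this $B$, the set $\cA$, the scales
$t_{k_1},\dots,t_{k_2}$, and $\mu=\mu_2=e^{-(\log N)^3/3}$. Hypothesis (a) again
follows from \eqref{eq:zero}. Hypothesis (c) holds because every height is at most
$1+\log\#\cA/\log B$. By \eqref{eq:sub} with $\ell=t_{k_1}$ and by \eqref{eq:first},
the measure in (b) is at most $N^4t_{k_1}^{10}\mu_1\le\mu_2$. Hence
\[
\mes\cR_{t_{k_2}}(\Lambda_1,\Lambda_2)\le N^{10}\mu_2 .
\]
A last application of \eqref{eq:sub}, with $\ell=t_{k_2}$, gives
$\mes\cR_N(\Lambda^0,\Lambda^\pm)\le CN^{14}\mu_2$.
\end{proof}

\section{Estimates on the evolution and the proof of Theorem~\ref{th:main}}

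\begin{proof}[Proof of Theorem~\ref{th:main}]
Since $K_0$ is arbitrary and $V$ may be replaced by $-V$, it suffices to consider
$K\in[0,K_0]$. Let $N$ run over the powers of $2$, and let $\cK_N$ be the set of
$K\in[0,K_0]$ with
\[
\dist(\sigma_{\Lambda^0},\,\sigma_{\Lambda^+}\cup\sigma_{\Lambda^-})<e^{-2N^\kappa}.
\]
By Lemma~\ref{lem:semi} with $M=9N$ and $\delta=e^{-2N^\kappa}$, the set $\cK_N$ is
covered by $N^C$ intervals, each contained in $\cR_N(\Lambda^0,\Lambda^+)$ or in
$\cR_N(\Lambda^0,\Lambda^-)$. By Proposition~\ref{prop:sep} their lengths are at most
$e^{-(\log N)^2}$. Therefore $\cK=\limsup_N\cK_N$ has Hausdorff dimension zero.

Fix $K\notin\cK$ and let $N$ be large. Split the unit circle into the set $Z$ of
points at distance at least $e^{-3N^\kappa}$ from $\sigma_{\Lambda^0}$ and its
complement $Z'$. The points of $Z'$ are at distance at least $e^{-3N^\kappa}$ from
$\sigma_{\Lambda^\pm}$. By \eqref{eq:low}, $|\chi_{\Lambda^0}|\ge e^{-o(N)}$ on $Z$ and
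$|\chi_{\Lambda^\pm}|\ge e^{-o(N)}$ on $Z'$. Let $|m|\le N$ and $4N\le|n|<8N$. The
spectral theorem and \eqref{eq:CH} with $I'=\IZ$ give
\[
\|\one_Z(U)\delta_m\|+\|\one_{Z'}(U)\delta_n\|\le e^{-4\gamma N+o(N)}.
\]
Consequently, for every Borel function $f$ with $|f|\le1$,
\begin{equation}\label{eq:final}
|\la\delta_n,f(U)\delta_m\ra|\le e^{-\gamma|n|/4}\qquad
\text{if }|n|\ge\max(n_0,8|m|).
\end{equation}
This proves (2) with $\gamma_0=\gamma/4$.

By \eqref{eq:final} each orbit $\{U^t\delta_m\}$ is relatively compact, so $U$ has pure
point spectrum. The eigenspace of an eigenvalue $z$ is spanned by the vectors
$\one_{\{z\}}(U)\delta_m$, which decay at the rate $\gamma_0$ by \eqref{eq:final}. The
Gram--Schmidt process yields (1). Finally, for large $j$, \eqref{eq:final} gives
\[
\|\one_{\{2^j\le|n|<2^{j+1}\}}U^t\psi\|\le\|\one_{\{|m|>2^{j-3}\}}\psi\|
+C2^je^{-\gamma_02^j}\|\psi\| .
\]
Squaring, multiplying by $2^{2js}$ with $s>0$, and summing over $j$, we obtain (3).
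\end{proof}

\appendix

\section{Equidistribution of the eigenvalues}

The following argument is an adaptation of the one in~\cite{SW}.

\begin{lemma}\label{lem:disc}
Assume \eqref{eq:DC1}. Let $K$ be real with $|K|\le K_0+2$, let $|I|=L$, and let
$e(\theta_1),\dots,e(\theta_L)$ be the eigenvalues of $U_I$ on $\ell^2(I)$. Then for
every arc $\Gamma\subset\TT$
\[
\bigl|\#\{j:\theta_j\in\Gamma\}-L\mes\Gamma\bigr|\le CL^{1-4\kappa}.
\]
\end{lemma}

\begin{proof}
Deleting the entries of $V$ that connect $I$ to its complement is a perturbation of
bounded trace norm. Hence, by \eqref{eq:cov}, for $t\ge1$
\[
\sum_je(t\theta_j)=\sum_{n\in I}e\bigl(t(an^2+bn)\bigr)g_t(b+2an)+O(t),\qquad
g_t(y)=U_y^t(0,0).
\]
Since $\|XU_y^s\delta_0\|\le Cs$, we have $|g_t'|\le Ct^2$. So the Fourier coefficients
of $g_t$ have $\ell^1$ norm at most $Ct^2$. Let $H=\lfloor L^{1/(2A+1)}\rfloor$. For
$1\le t\le H$ and any real $\beta$, van der Corput's inequality and \eqref{eq:DC1} give
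\[
\Bigl|\sum_{n\in I}e(tan^2+\beta n)\Bigr|^2
\le\frac{CL^2}H+\frac{CL}H\sum_{h=1}^H\frac1{\|2tha\|}\le\frac{CL^2}H .
\]
Thus $|\sum_je(t\theta_j)|\le Ct^2LH^{-1/2}$. The Erd\H{o}s--Tur\'an
inequality~\cite{KN}, with the frequencies $t\le H^{1/6}$, now bounds the discrepancy
by $CLH^{-1/6}\le CL^{1-4\kappa}$.
\end{proof}

\section{Semi-algebraic estimates for resonances}

We use the following consequence of quantitative quantifier elimination~\cite{BPR}.
Consider a first order formula with a bounded number of real variables and a bounded
number of polynomial inequalities, of degree at most $d\ge2$. A subset of $\IR$ defined
by such a formula is a union of at most $d^C$ intervals.

For intervals $Q,Q'$ let $\cB(\delta)$ be the set of $(K,y)\in[0,K_0]\times[0,1]$ such
that $\dist(\sigma_Q(K),\sigma_{Q'}(K))<\delta$ when $b=y$.

\begin{lemma}\label{lem:semi}
Let $M$ be large, $Q,Q'\subset[-M,M]$ and $e^{-M}\le\delta\le1$. There is a set
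$\widetilde\cB$ with $\cB(\delta)\subset\widetilde\cB\subset\cB(M\delta)$ such that
each of the following sets is a union of at most $M^C$ intervals:
\begin{itemize}
\item the section $\widetilde\cB_y=\{K:(K,y)\in\widetilde\cB\}$, for any $y$;
\item the set of $y$ for which $\widetilde\cB_y$ contains a closed interval of a
prescribed length.
\end{itemize}
\end{lemma}

\begin{proof}
By truncating Taylor series, approximate $U_Q$ and $U_{Q'}$ within $\delta$ by matrices
$Y_1$ and $Y_2$ that are polynomials in $(K,y)$ of degree at most $M^2$. Let
$\widetilde\cB$ be the set of $(K,y)\in[0,K_0]\times[0,1]$ for which there is $z\in\IC$
with
\[
|\det(z-Y_i)|^2\le4\delta^2\|\operatorname{adj}(z-Y_i)\|_{HS}^2,\qquad i=1,2 .
\]
This inequality holds if the least singular value of $z-Y_i$ is at most $2\delta$, and
it implies that this singular value is at most $2\delta\sqrt{2M+1}$. Since $U_Q$ and
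$U_{Q'}$ are unitary, the two inclusions follow. The bounds on the number of intervals
follow from the result quoted above.
\end{proof}

\begin{lemma}\label{lem:count}
Assume \eqref{eq:DC1}. There is $C_2$ such that the following holds for large $M$ and
$N$. Let $Q,Q'\subset[0,M]$ be disjoint intervals and let
$e^{-M/2}\le\lambda\le M^{-C_2}N^{-A-1}$. Then there are at most $M^{C_2}$ integers
$|n|\le10N$ with
\[
\mes\bigl\{K\in[0,K_0]:\dist(\sigma_{Q+n}(K),\sigma_{Q'+n}(K))<3\lambda^2\bigr\}
>\lambda .
\]
\end{lemma}

\begin{proof}
Fix $K$. By Rellich's theorem~\cite{Kat}, the eigenvalues of $U_Q$ with $b=y$ can be
written as $e(\theta_i(y))$ with real-analytic $\theta_i$, and
$\theta_i'=\la\psi_i,X\psi_i\ra$ for normalized eigenvectors $\psi_i$. The same holds
for the eigenphases $\vartheta_j$ of $U_{Q'}$. Since $Q$ and $Q'$ are disjoint,
$1\le|\theta_i'-\vartheta_j'|\le M$. Summing over $i,j$ and integrating in $K$, we find
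$\mes\cB(\ve)\le CM^3\ve$ for all $\ve>0$.

Let $\widetilde\cB$ be given by Lemma~\ref{lem:semi} with $\delta=3\lambda^2$, so that
$\mes\widetilde\cB\le CM^4\lambda^2$. By \eqref{eq:cov}, translation by $n$ replaces $b$
by $y_n=b+2an$ mod $1$ and multiplies both spectra by the same unimodular factor.
Therefore, for each $n$ in the statement, the section $\widetilde\cB_{y_n}$ contains a
closed interval of length $M^{-C}\lambda$. The set of $y$ with this property is a union
of at most $M^C$ intervals, and by Fubini's theorem its measure is at most
$M^{C_2}\lambda\le N^{-A-1}$. By \eqref{eq:DC1} the points $y_n$ with $|n|\le10N$ are
$c(40N)^{-A}$-separated. So each of these intervals contains at most one of them.
\end{proof}

\end{document}
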